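\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{tm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{col}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth convex sets]{Edgeworth approximations on smooth convex sets\\ without Cram\'er's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the probability that a normalized sum of $N$ independent identically distributed random vectors lies in a convex body whose boundary is smooth and has positive Gaussian curvature. In dimensions $d\ge33$ the one-term Edgeworth expansion is shown to approximate this probability with the optimal error $O(N^{-1})$, assuming only a finite fourth moment. This rate was known for ellipsoids, while the rate for general bodies was $O(N^{-d/(d+1)})$. If the cubic form of the boundary is not reducible, the two-term expansion holds with remainder $o(N^{-1})$, again with no smoothness condition on the summands. Among analytic bodies, ellipsoids are the only exceptions.
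\end{abstract}
\maketitle

\section{Introduction and Results}

{\bf 1.1.} Let $X,X_1,X_2,\dots$ be independent identically distributed random vectors in $\RR^d$ with mean zero and identity covariance matrix. Put $S_N=N^{-1/2}(X_1+\dots+X_N)$. If third moments exist, the Gaussian law approximates $\P\{S_N\in B\}$ with error $O(N^{-1/2})$, uniformly over convex sets $B$. Edgeworth expansions do better when the law of $X$ is smooth enough, for instance under Cram\'er's condition
\[
\limsup_{|t|\to\infty}|\E\exp\{i\ip tX\}|<1,
\]
see Bhattacharya and Rao (1986) \cite{BR}. In general they do not. For a lattice law the probability of a half-space can move in jumps of order $N^{-1/2}$.

Curvature of the set can take the place of smoothness of the law. Assuming four moments, Esseen (1945) \cite{Es45} obtained the rate $O(N^{-d/(d+1)})$ for centered balls. Matthes (1975) \cite{Mat} proved the same rate for the one-term Edgeworth expansion on smooth convex bodies of positive curvature. For ellipsoids the optimal rate $O(N^{-1})$ was established by Bentkus and G\"otze (1997) \cite{BG97} for $d\ge9$, and by G\"otze and Zaitsev (2014) \cite{GZ} for $d\ge5$, the smallest possible dimension. Both proofs depend on the boundary being a level set of a quadratic form. For general bodies and general laws we know of no improvement of Matthes' exponent.

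These results run parallel to estimates for the number of lattice points in dilated bodies, as explained by Bentkus and G\"otze (1999) \cite{BG99}. Matthes' theorem corresponds to that of Hlawka (1950) \cite{Hl}, and the rate $O(N^{-1})$ corresponds to the remainder conjectured for smooth bodies in dimensions $d\ge5$. See Guo (2012) \cite{Guo} for that conjecture and for the best published bound known to us. Lattice point estimates, however, bear on lattice laws only. A general law has no arithmetic structure to exploit.

In this paper we prove the rate $O(N^{-1})$ for all smooth convex bodies of positive curvature and all laws with a finite fourth moment, in every dimension $d\ge33$. We also give a condition on the body alone under which the next term of the expansion is valid.

\smallskip
{\bf Remark.} {\it The difficulty lies at frequencies of order $N$, where the characteristic function of a defining function of the body, evaluated at $S_N$, need not be small. G\"otze and Bloznelis (2021) \cite{GB} met the same difficulty for asymptotically linear symmetric statistics. They showed that the large maxima of a conditional characteristic function are separated both in the frequency and in the conditioning data, provided the quadratic part of the statistic is not a multiple of its linear part. A Littlewood--Offord bound then shows that the data rarely produce such a maximum. We use their idea one degree higher. The quadratic and cubic Taylor forms of the boundary take over the roles of the linear and quadratic parts.}

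\medskip
{\bf 1.2.} Let $\kappa_j(t)$ be the $j$-th cumulant of $\ip tX$, and write
\[
A_1(t)=\frac{i^3\kappa_3(t)}{6\sqrt N},\qquad A_2(t)=\frac{i^4\kappa_4(t)}{24N}.
\]
The one-term and two-term Edgeworth expansions are the signed measures $G_1,G_2$ with characteristic functions
\begin{equation}\label{edge}
e^{-|t|^2/2}(1+A_1),\qquad e^{-|t|^2/2}\bigl(1+A_1+A_2+A_1^2/2\bigr).
\end{equation}
For a convex body $B$ and $j=1,2$ we shall bound
\[
\Delta_j=\sup\bigl\{|\P\{S_N\in b+rB\}-G_j(b+rB)|:\ b\in\RR^d,\ 0<r\le N^{1/4}\bigr\}.
\]
Some restriction on $r$ is necessary, since half-spaces are limits of the sets $b+rB$. We use the following conditions.

\smallskip
(i) {\it Moment condition.} We have $\E|X|^4\le M_*$ for some constant $M_*$.

\smallskip
(ii) {\it Curvature condition.} The boundary $\partial B$ is of class $C^\infty$ and has positive Gaussian curvature everywhere.

\smallskip
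These two conditions cannot give a remainder $o(N^{-1})$.

\smallskip
{\bf Example 1.} Let $B$ be the unit ball and let $X$ be uniform on $\{-1,1\}^d$, $d\ge3$. The integer $N|S_N|^2$ is at most $2dN$ with probability at least $1/2$. Hence it takes some positive value with probability at least $c/N$. Since $G_j(rB)$ is continuous in $r$, we get $\Delta_j\ge c'/N$ for large $N$ and $j=1,2$.

\smallskip
Let $F$ be a smooth function that vanishes on $\partial B$ and has non-zero gradient there. Call $y\in\partial B$ {\it reducible} if there is a linear form $\ell$ such that
\begin{equation}\label{red}
F'''(y)[v,v,v]=\ell(v)\,F''(y)[v,v]\qquad\text{for all $v$ tangent to $\partial B$ at $y$.}
\end{equation}
This property does not depend on the choice of $F$ and is invariant under affine maps. It says that the Fubini--Pick form of $\partial B$ vanishes at $y$. Every point of an ellipsoid is reducible.

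\smallskip
(iii) {\it Non-reducibility.} The reducible points of $\partial B$ have surface measure zero.

\begin{tm}\label{T1}
Let $d\ge33$ and assume {\rm(i)} and {\rm(ii)}. Then $\Delta_1\le C_*N^{-1}$ for all $N\ge1$, where $C_*$ depends only on $B$ and $M_*$.
\end{tm}

\begin{tm}\label{T2}
Let $d\ge33$ and assume {\rm(i)}, {\rm(ii)} and {\rm(iii)}. Then $\Delta_2=o(N^{-1})$ as $N\to\infty$.
\end{tm}

A linear change of variables extends both theorems to any non-singular covariance matrix.

\begin{col}\label{C1}
Let $d\ge33$ and assume {\rm(i)}. Let $\|\cdot\|$ be a norm whose unit ball satisfies {\rm(ii)}, and let $Z$ be standard normal in $\RR^d$. Then
\[
\sup_{r>0}\bigl|\P\{\|S_N\|\le r\}-\P\{\|Z\|\le r\}\bigr|\le C_*N^{-1}.
\]
\end{col}

\begin{col}\label{C2}
Let $d\ge33$ and let $B$ satisfy {\rm(ii)} and have real analytic boundary. Then $\Delta_2=o(N^{-1})$ holds for every centered law with non-singular covariance matrix and finite fourth moment if and only if $B$ is not an ellipsoid.
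\end{col}

{\bf Remark 1.} The number $33$ comes from the method. One expects Theorem \ref{T1} to hold for $d\ge5$, and the dimensions $5\le d\le32$ are not settled here. Our proof of Theorem \ref{T2} gives no explicit rate.

\medskip
{\bf 1.3.} Let us indicate what is borrowed. From \cite{GB} we take the randomization by signs, the localization of large frequencies to the level set, and the separation of maxima under non-reducibility. Step 2 of Section 3.4 is modeled on their Lemma 2. They use Kleitman's theorem \cite{Kl}; in finite dimensions a concentration bound of the type of Esseen \cite{Es66} and Hal\'asz \cite{Ha} suffices.

Lemmas \ref{Lsep} and \ref{Lint} adapt the multiplicative inequality and the integration procedure of Bentkus and G\"otze \cite{BG97,BG99}. We need them relative to thin cells, and for two different quadratic forms. A related repulsion principle was used by Rydin Myerson \cite{RM}. The differencing in Lemma \ref{Lcub} is Weyl's, in the probabilistic form of G\"otze \cite{G79}. Lemma \ref{LDL} is a real version of an argument of Davenport and Lewis \cite{DL}. The extremal problem in Lemma \ref{Lreg} was suggested by Schmidt's regularization \cite{Sch} and by Derksen's $G$-stable rank \cite{De}. Its use to choose the conditioning is the main new step.

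Sections 2--5 contain the proofs. Two appendices collect the auxiliary results.

\section{Proof of Theorems \ref{T1} and \ref{T2}}

{\bf 2.1.} Here is the plan. We condition so that the sum becomes a sum of fixed vectors with random signs. Then we smooth the indicator of the body and split it into frequency ranges. Small frequencies produce the Edgeworth expansion. At medium frequencies the curvature gives decay.

At large frequencies we cut the boundary into caps on which the phase is a cubic polynomial. For a quadratic phase, the separation of large maxima would give the bound we need. The cubic term moves these maxima and spreads them over a set that is too large by some factor $K$. We condition further, on a cell where the cubic term is either bounded or of high rank. In the second case it reduces the maxima by a factor $K^{-7/4}$, which pays for the loss.

\medskip
{\bf 2.2. Notation.} Write $e(s)=\exp\{2\pi is\}$ and $h(x)=\int\hat h(\xi)e(\ip\xi x)\,d\xi$. Let $\BB$ be the closed unit ball, $\sigma$ surface measure, and $\pi_V$ the orthogonal projection onto $V$. The singular values of a matrix or bilinear form $M$ are $s_1(M)\ge s_2(M)\ge\dots$. Matrices and multilinear forms carry the operator norm.

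We fix a parameter $A\ge1$. The positive constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $B$, $M_*$ and $A$. We assume that $N$ is sufficiently large, since for bounded $N$ Theorem \ref{T1} is trivial.

We may assume that $0$ is interior to $B$. Let $\|\cdot\|_B$ be the Minkowski functional of $B$ and put $F(x)=\|x\|_B^2-1$. By (ii), $F$ is smooth with positive definite Hessian on $\RR^d\setminus\{0\}$. Put
\[
R=\sqrt N,\qquad \rho=rR,\qquad H=\sqrt\rho,\qquad \varphi(x)=\rho^2F(x/\rho).
\]
Let $S=RS_N$ and let $G$ be the image of $G_2$ under $x\mapsto Rx$. We have to estimate
\[
\delta=|\P\{S-b\in\rho B\}-G(b+\rho B)|,\qquad b\in\RR^d,\quad \rho\le R^{3/2}.
\]
Since $B$ is convex, $\partial(\rho B)$ has measure $O(\min\{\rho,s\}^{d-1})$ in any ball of radius $s$. Hence, uniformly in $x_0\in\RR^d$ and $1/2\le t\le2$,
\begin{equation}\label{surf}
\frac1{\rho R^d}\int_{\partial(t\rho B)}e^{-c|x-x_0|^2/N}\,d\sigma(x)\lesssim\frac{\min\{r^{d-2},r^{-1}\}}N .
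\end{equation}

\medskip
{\bf 2.3.} {\it Randomization.} Call $x_1,\dots,x_d\in\RR^d$ a {\it frame} if
\[
\max_j|x_j|\le C_0,\qquad \sum_j\ip{x_j}\theta^2\ge C_0^{-2}|\theta|^2\quad\text{for all }\theta\in\RR^d .
\]
A {\it walk} is a random vector
\[
Y=y_*+\sum_{i=1}^n\sum_{j=1}^d\e_{ij}x_{ij},\qquad N/C_0\le n\le N,
\]
where $y_*\in\RR^d$, each $(x_{i1},\dots,x_{id})$ is a non-random frame, and the $\e_{ij}$ are independent symmetric signs. Translates of walks are walks. We write
\[
\omega(x)=\exp\{-c|x-y_*|^2/N\},
\]
where $c$ may decrease from one occurrence to the next.

By Lemma \ref{Lwalk}, for a suitable $C_0$ the law of $S$ is a mixture of laws of walks, apart from a part of mass $O(e^{-cN})$. Moreover, every walk satisfies the Littlewood--Offord bound
\begin{equation}\label{LO}
\P\{|Y-x|\le1\}\lesssim R^{-d}\omega(x).
\end{equation}
If $\rho\le R^{3/4}$, both terms in $\delta$ are therefore $O(R^{-d/4})=O(N^{-2})$. From now on
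\begin{equation}\label{range}
R^{3/4}\le\rho\le R^{3/2}.
\end{equation}

{\it Smoothing.} Let $\varkappa\ge0$ be an even Schwartz function on $\RR$ with integral one and with $\hat\varkappa$ supported in $[-1,1]$. Let $\Xi$ be the indicator of $(-\infty,0]$ and put $\tau(s)=\int_{(|s|-1)_+}^\infty\varkappa$. Then $|\Xi*\varkappa-\Xi|\le C\tau*\varkappa$, so the functions
\[
\Xi^\pm=\Xi*\varkappa\pm C\tau*\varkappa
\]
satisfy $\Xi^-\le\Xi\le\Xi^+$. Their difference is a Schwartz function. The Fourier transform $\vartheta_\pm$ of $(\Xi^\pm)'$ is smooth and supported in $[-1,1]$.

Fix a smooth function $0\le w\le1$, supported in $\{1/2<\|x\|_B<2\}$ and equal to one near $\partial B$. Define
\[
f^\pm(x)=w(x/\rho)\,\Xi^\pm(A\varphi(x))+(1-w(x/\rho))\mathbf 1_B(x/\rho).
\]
Then $f^-\le\mathbf 1_{\rho B}\le f^+$. The density of $G$ is $O(R^{-d}e^{-|x|^2/4N})$, and $|\nabla\varphi|\asymp\rho$ on the support of $w(\cdot/\rho)$. The coarea formula and \eqref{surf} give
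\begin{equation}\label{smooth}
\int(f^+-f^-)(x-b)\,|G|(dx)\le\frac{c_0}{AN},
\end{equation}
where $c_0$ does not depend on $A$.

\smallskip
{\it Splitting the frequencies.} Let $\chi$ be smooth, even, equal to one on $[-1,1]$ and supported in $[-2,2]$. Let $a_0$ be the largest integer power of two not exceeding $c_2/\rho$, where the small constant $c_2$ is chosen in Section 5. Below, $a$ runs over the powers of two with $a_0<a\le2A$. Fix one of the signs $\pm$ and define $g_a$ by
\[
\hat g_a(\alpha)=\frac{\vartheta_\pm(\alpha/A)}{2\pi i\alpha}\bigl(\chi(\alpha/a)-\chi(2\alpha/a)\bigr).
\]
Thus $\hat g_a$ is supported in $a/2\le|\alpha|\le2a$, and for every fixed $q$
\begin{equation}\label{ga}
|\hat g_a|\lesssim a^{-1},\qquad |g_a(s)|\lesssim(1+a|s|)^{-q}.
\end{equation}
We have $\Xi^\pm(As)=\Xi_0(s)+\sum_ag_a(s)$, where $\Xi_0$ is the convolution of $\Xi^\pm(A\,\cdot)$ with the function whose Fourier transform is $\chi(\cdot/a_0)$. Accordingly
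\[
f^\pm=f_0+f_1,\qquad f_1(x)=w(x/\rho)\sum_ag_a(\varphi(x)),
\]
and both $f_0$ and $f_1$ are $O(1)$.

Put $\e_N=\E|X|^4\min\{1,|X|/R\}$. Then $N^{-1/2}\le\e_N\le M_*$ and $\e_N\to0$. In Section 5 we find an even Schwartz function $\cK$ on $\RR^d$, independent of $N$, such that for all bounded measurable $f$
\begin{equation}\label{low1}
\Bigl|\E f(S)-\int f\,dG\Bigr|\lesssim\frac{\e_N}N\|f\|_\infty+|\E(f-f*\cK)(S)|,
\end{equation}
and such that
\begin{equation}\label{low2}
\|f_0-f_0*\cK\|_\infty\lesssim N^{-2}.
\end{equation}
Let $J_a$ be the supremum of $|\E\,w(Y/\rho)g_a(\varphi(Y))|$ over all walks and both choices of sign. The function $f_1*\cK$ is a superposition of translates of $f_1$. Applying \eqref{low1} to $f^\pm(\cdot-b)$ and using \eqref{smooth} and \eqref{low2}, we obtain
\begin{equation}\label{main}
\delta\le\frac{c_0}{AN}+C\Bigl(\frac{\e_N}N+\sum_aJ_a\Bigr).
\end{equation}
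In Section 3 we show that
\begin{align}
J_a&\lesssim N^{-3/2}&&\text{for }a\le\rho^{-1/4},\label{med}\\
J_a&\lesssim N^{-2}+a^{1/28}N^{-1}\min\{r^{d-2},r^{-1}\}&&\text{for }a>\rho^{-1/4},\label{large}
\end{align}
and that under (iii), for each fixed $a$,
\begin{equation}\label{little}
NJ_a\to0\quad\text{as }N\to\infty,\text{ uniformly in the range \eqref{range}}.
\end{equation}

There are $O(\log N)$ values of $a$. With $A=1$, the bounds \eqref{main}--\eqref{large} give $\Delta_2\lesssim N^{-1}$. The total variation of $G_2-G_1$ is $O(N^{-1})$, so Theorem \ref{T1} follows.

Under (iii), dominated convergence in the sum over $a$ gives $\limsup N\Delta_2\le c_0/A$. Since $A$ is arbitrary, Theorem \ref{T2} follows.\qed

\medskip
{\bf 2.4.} {\it Proof of Corollary \ref{C1}.} The correction term of $G_1$ has an odd density, so it vanishes on symmetric sets. This settles $r\le N^{1/4}$. For larger $r$ both probabilities are $1-O(N^{-1})$, by monotonicity.\qed

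\smallskip
{\it Proof of Corollary \ref{C2}.} For an ellipsoid, apply an affine map to Example 1. In general the reducible points form an analytic subset of the connected manifold $\partial B$. So either (iii) holds and Theorem \ref{T2} applies, or all points are reducible.

In the latter case we use the Maschke--Pick--Berwald theorem, see Nomizu and Pinkall \cite{NP}. It states that if a smooth function $\psi$ of at least two variables has a non-degenerate Hessian, and the cubic form $\psi'''$ is divisible by the quadratic form $\psi''$ at every point, then the graph of $\psi$ lies locally in a quadric. For a graph, this hypothesis is \eqref{red}. By analyticity and compactness, $B$ is an ellipsoid.\qed

\section{Large frequencies}

We prove \eqref{large} and \eqref{little}, using the lemmas of Section 4 and Appendix 1. The simpler bound \eqref{med} is proved at the end of the section.

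\medskip
{\bf 3.1. Notation.} Fix a walk $Y$. A {\it cell} is a symmetric matrix $D\ge I$; we think of it as the ellipsoid $D\BB$. Put $[D]=R^{-d}\det D$. For a real function $Q$ and $z\in\RR^d$ define
\[
\cS(Q;D,z)=[D]^{-1}\sup_{W,\theta}\bigl|\E\,W(D^{-1}(Y-z))\,e(Q(Y)+\ip\theta Y)\bigr| .
\]
The supremum is over $\theta\in\RR^d$ and over complex functions $W$ supported in $\BB$ with $\|W\|_{C^{d+1}}\le1$. For a symmetric matrix $M$ and a subspace $V$ put
\[
\Psi(M;D)=\sup_z\cS\bigl(\tfrac12\ip{M\,\cdot}{\cdot};D,z\bigr),\qquad D_{V,L}=L\pi_V+\pi_{V^\perp}\quad(L\ge1).
\]
Fix a smooth function $\chi_d\ge0$ with integral one, supported in $\BB$ and positive in its interior. We shall use three rules.

\smallskip
(a) {\it Mass.} By \eqref{LO}, $\P\{Y\in z+CD\BB\}\lesssim[D]$. Hence $\cS(Q;D,z)\lesssim1$. If $\|D\|\lesssim R$, then also $\cS(Q;D,z)\lesssim\omega(z)$.

\smallskip
(b) {\it Perturbation.} Suppose that $v\mapsto(Q-\tilde Q)(z+Dv)$ is the sum of an affine function and a function of norm $O(1)$ in $C^{d+1}(\BB)$. Then $\cS(Q;D,z)\lesssim\cS(\tilde Q;D,z)$, because the difference can be absorbed in $W$ and $\theta$.

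\smallskip
(c) {\it Subdivision.} Let $\|D^{-1}D'\|\lesssim1$, and let $W$ be supported in $C\BB$ with $\|W\|_{C^{d+1}}\lesssim1$. Inserting $1=(\det D')^{-1}\int\chi_d(D'^{-1}(Y-x))\,dx$ gives
\[
\bigl|\E\,W(D^{-1}(Y-z))\,e(Q(Y)+\ip\theta Y)\bigr|\lesssim R^{-d}\int\cS(Q;D',x)\,dx .
\]
The integral is over those $x$ for which $x+D'\BB$ meets the support of $W(D^{-1}(\cdot-z))$. They lie in $z+CD\BB$, with a larger $C$. In particular $\Psi(M;D)\lesssim\Psi(M;D')$.

\medskip
{\bf 3.2. Localization to caps.} Let $a>\rho^{-1/4}$. By \eqref{ga}, replacing $w(Y/\rho)$ by $\chi(\varphi(Y)/\rho)$ changes $J_a$ by $O(N^{-2})$. The new weight is supported within distance $O(1)$ of $\partial(\rho B)$. On that set the function
\[
\nu(x)=H^{1-d}\int_{\partial(\rho B)}\chi_d((x-y)/H)\,d\sigma(y)
\]
satisfies $\nu\asymp1$, and its derivatives of order $j$ are $O(H^{-j})$. For $y\in\partial(\rho B)$ put
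\[
W_y(x)=\frac{\chi(\varphi(x)/\rho)\,\chi_d((x-y)/H)}{\nu(x)},\qquad
\Gamma(y)=H^{3-d}R^d\,\bigl|\E\,W_y(Y)g_a(\varphi(Y))\bigr| .
\]
Since $H^2=\rho$, we have
\begin{equation}\label{caps}
\bigl|\E\,\chi(\varphi(Y)/\rho)g_a(\varphi(Y))\bigr|\le\frac1{\rho R^d}\int_{\partial(\rho B)}\Gamma(y)\,d\sigma(y).
\end{equation}
We shall prove that
\begin{equation}\label{G1}
\Gamma(y)\lesssim a^{1/28}\omega(y),
\end{equation}
and that for fixed $a$ and a fixed non-reducible point $y_0\in\partial B$
\begin{equation}\label{G2}
\Gamma^*_\rho(y_0):=\sup\Gamma(\rho y_0)\to0\qquad\text{as }\rho\to\infty .
\end{equation}
Here the supremum is over all $N$ satisfying \eqref{range} and all walks.

The bound \eqref{large} follows from \eqref{caps}, \eqref{G1} and \eqref{surf}. The function $\Gamma_\rho^*$ is lower semicontinuous, and it is bounded by \eqref{G1}. So under (iii) we have $\int_{\partial B}\Gamma^*_\rho\,d\sigma\to0$. Then \eqref{caps} and \eqref{large} give
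\[
NJ_a\lesssim N^{-1}+\min\{r^{-1},\,r^{d-2}o(1)\},
\]
which implies \eqref{little}.

Fix $y=\rho y_0$. Let $\cE$ be the tangent space of $\partial B$ at $y_0$, and put $D_0=D_{\cE,H}$, so that $[D_0]=H^{d-1}R^{-d}$. Let $M=F''(y_0)$, and let $T$ be the restriction of $F'''(y_0)$ to $\cE$, extended to $\RR^d$ through $\pi_\cE$. Define
\[
Q(y+h)=\tfrac12\ip{Mh}h+\tfrac1{6\rho}T(h,h,h).
\]
Taylor's formula gives
\begin{equation}\label{taylor}
\varphi(y+h)=\rho\ip{\nabla F(y_0)}h+Q(y+h)+\mathcal R(h),
\end{equation}
where $v\mapsto\mathcal R(D_0v)$ is $O(1)$ on bounded sets, together with its derivatives. Indeed, the omitted cubic terms contain the normal component of $h$ and are $O(H^2/\rho)$. The fourth order remainder is $O(H^4/\rho^2)$.

It follows from \eqref{taylor} that $v\mapsto W_y(y+D_0v)$ is supported in $C\BB$ and has bounded derivatives. Write $g_a$ as a Fourier integral, absorb $e(\alpha\mathcal R)$ in the weight, and use rule (c). For every cell $D$ with $\|D_0^{-1}D\|\lesssim1$ we obtain
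\begin{equation}\label{basic}
\Gamma(y)\lesssim\frac{H^2}{|\Omega|}\int_\Omega\frac1a\int_{a/4}^{4a}\cS(\alpha Q;D,x)\,d\alpha\,dx,\qquad\Omega=y+CD_0\BB .
\end{equation}
Negative $\alpha$ are covered by complex conjugation. For $x\in\Omega$ the Hessian of $Q$ is
\begin{equation}\label{hess}
M_x=M+\rho^{-1}T(x-y,\cdot,\cdot)=M+O(H^{-1}).
\end{equation}
In particular $M_x$ is bounded and uniformly positive definite.

\medskip
{\bf 3.3. Proof of \eqref{G1}.} Apply Lemma \ref{Lreg} to $T$ on $\cE$. It yields a symmetric map $0<\Lambda\le I$ of $\cE$ and a number $K_0=H\|T\circ\Lambda\|\lesssim H$. At most $13$ eigenvalues of $\Lambda$ differ from one, and $\dim\cE\ge32$. So $\Lambda$ is the identity on a subspace $V\subset\cE$ of dimension $19$. Put
\[
D=H\Lambda\pi_\cE+I,\qquad K=1+aK_0,\qquad L=HK^{-1/2}\gtrsim H^{1/2}.
\]
Fix $x\in\Omega$, and let $f(\alpha)=\cS(\alpha Q;D,x)$ for $a/4\le\alpha\le4a$.

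\smallskip
{\it Step 1. The gain from the cubic term.} For $|u|\le2$,
\[
\alpha\rho^{-1}T(Du,D\,\cdot,D\,\cdot)=\alpha H\,T(\Lambda\pi_\cE u,\Lambda\pi_\cE\,\cdot,\Lambda\pi_\cE\,\cdot)+O(1).
\]
If $K_0\lesssim1$, then $K\lesssim1$, and \eqref{gain} below follows from rule (a). Otherwise Lemma \ref{Lreg} provides a subspace of dimension $4$ to which Lemma \ref{Lcub} applies with $m=4$. In both cases
\begin{equation}\label{gain}
f(\alpha)\lesssim K^{-7/4}.
\end{equation}

{\it Step 2. Reduction to a quadratic phase.} Subdivide $D$ into cells $D_{V,L}$, with centers $x'\in x+CD\BB$. Let $h=D_{V,L}v$. Up to an affine function of $h$, the difference $\alpha Q(x'+h)-\frac\alpha2\ip{M_xh}h$ equals
\begin{equation}\label{pert}
\frac\alpha\rho\Bigl(\tfrac12T(x'-x,h,h)+\tfrac16T(h,h,h)\Bigr).
\end{equation}
Here $x'-x=H\Lambda v'+O(1)$ with $v'\in\cE$, $|v'|\lesssim1$, and $h=K^{-1/2}H\Lambda\pi_Vv+\pi_{V^\perp}v$. All these vectors are $O(H)$, so every term containing a bounded vector is $O(H^2/\rho)=O(1)$. The remaining terms are $O(aK_0/K)=O(1)$. Thus \eqref{pert} is a polynomial in $v$ with bounded coefficients. Rules (b) and (c) give
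\begin{equation}\label{quad}
f(\alpha)\lesssim\Psi(\alpha M_x;D_{V,L}).
\end{equation}

{\it Step 3. Integration.} Since $a>H^{-1/2}$, we have $1/(aL^2)\lesssim a$. Hence $f\lesssim a^{19/2}$, by \eqref{quad} and Lemma \ref{Lquad}(b). Rule (a) gives $f\lesssim\omega(y)$. Together with \eqref{gain}, this shows
\[
f\lesssim\lambda_0:=\min\{K^{-7/4},\,a^{19/2},\,\omega(y)\}.
\]
By \eqref{quad} and Lemma \ref{Lsep}, for $\beta=|\alpha-\alpha'|>0$,
\[
f(\alpha)f(\alpha')\lesssim\bigl(\beta+1/(\beta L^2)\bigr)^{19/2}.
\]
The term $e^{-cN}$ of that lemma is absorbed, since $\beta+1/(\beta L^2)\ge1/L\ge1/R$. We have $\lambda_0^{4/19}\le a^2\lesssim a$, so Lemma \ref{Lint} yields
\[
\frac{H^2}a\int_{a/4}^{4a}f(\alpha)\,d\alpha\lesssim K\lambda_0^{11/19}.
\]
Bound $\lambda_0$ by the geometric mean of its three terms, with weights $76/77$, $1/154$ and $1/154$. This gives $\lambda_0^{11/19}\le K^{-1}a^{1/28}\omega(y)$. Now \eqref{G1} follows from \eqref{basic}.

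\medskip
{\bf 3.4. Proof of \eqref{G2}.} In this subsection constants may also depend on $a$ and $y_0$. The forms $M$ and $T$ are fixed, and $H\to\infty$.

\smallskip
{\it Step 1. High rank.} Apply Lemma \ref{LDL} to $T$ on $\cE$, with $m=5$. In the first alternative of that lemma, Lemma \ref{Lcub} applies with $D=D_0$ and $K\asymp H$. It gives $\cS(\alpha Q;D_0,x)\lesssim H^{-9/4}$, and then $\Gamma(y)\lesssim H^{-1/4}$ by \eqref{basic}.

In the second alternative, $T$ vanishes on a subspace $V\subset\cE$ of dimension $k\ge d-13\ge20$. Put $D=D_{V,H}$. The polynomial $\rho^{-1}T(Dv,Dv,Dv)$ has bounded coefficients, so rule (b) gives
\begin{equation}\label{quad2}
\cS(\alpha Q;D,x)\lesssim\Psi(\alpha M_x;D).
\end{equation}
There remain two cases.

\smallskip
{\it Step 2. The maxima are separated in $x$.} Assume that for some unit vector $v_0\in\cE$ the form $T_1=T(v_0,\cdot,\cdot)$, restricted to $V$, is not a multiple of the restriction of $M$. Fix $0<\lambda<1$. Call $(\alpha,x)\in[a/4,4a]\times\Omega$ {\it resonant} if $\Psi(\alpha M_x;D)>\lambda$. Let $\Omega_\lambda$ be the set of those $x$ that occur in a resonant pair. It is relatively open, because $\Psi$ is lower semicontinuous.

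By Lemmas \ref{Lsep} and \ref{Lint}, the integral of $\Psi(\alpha M_x;D)$ over $\alpha$ is $O(H^{-2})$ for every $x\in\Omega$, and $O(\lambda^{1-8/k}H^{-2})$ for $x\notin\Omega_\lambda$. Hence \eqref{basic} and \eqref{quad2} give
\begin{equation}\label{res}
\Gamma(y)\lesssim\lambda^{1-8/k}+|\Omega_\lambda|/|\Omega| .
\end{equation}

Let $(\alpha,x)$ and $(\alpha',x+tv_0)$ be resonant, with $\beta=|\alpha-\alpha'|\le\beta_0$. Here $\beta_0=\beta_0(\lambda)$ is small. We claim that $|t|\lesssim\lambda^{-4}$ for large $H$. Since $|t|\lesssim H$, the matrix
\[
\tilde M=\alpha M_x-\alpha'M_{x+tv_0}=(\alpha-\alpha')M_x-\alpha't\rho^{-1}T_1
\]
equals $(\alpha-\alpha')M_x+O(H^{-1})$.

Suppose that $\beta\ge C_1/H$, where $C_1$ is a large constant. Then $\tilde M$ satisfies the hypothesis of Lemma \ref{Lquad}(b), and Lemma \ref{Lsep} gives $\lambda^2\lesssim(\beta_0+H^{-1})^{k/2}$. This is false when $\beta_0$ is small and $H$ is large.

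Therefore $\beta<C_1/H$. Then $\|\tilde MD\|\lesssim1$, and by \eqref{hess}
\[
\tilde M=(\alpha-\alpha')M-\alpha'tH^{-2}T_1+O(H^{-2}).
\]
The restrictions of $M$ and $T_1$ to $V$ are linearly independent. It follows that $s_1(D\tilde MD)\ge c|t|-C$. Lemmas \ref{Lquad}(a) and \ref{Lsep} give $\lambda^2\lesssim(1+|t|)^{-1/2}+e^{-cN}$, which proves the claim.

Cover $[a/4,4a]$ by $O(1/\beta_0)$ intervals of length $\beta_0$. By the claim, every line parallel to $v_0$ meets $\Omega_\lambda$ in a set of measure $O(\lambda^{-4}/\beta_0)$. The ellipsoid $\Omega$ has a semi-axis of length $\asymp H$ in the direction $v_0$. So $|\Omega_\lambda|/|\Omega|\lesssim\lambda^{-4}/(\beta_0H)$. Letting first $H\to\infty$ and then $\lambda\to0$ in \eqref{res}, we obtain \eqref{G2}.

\smallskip
{\it Step 3. The maxima can be kept in place.} In the remaining case there is a linear form $\ell$ on $\cE$ such that
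\[
T(u,v,v')=\ell(u)\ip{Mv}{v'}\qquad\text{for }u\in\cE,\ v,v'\in V .
\]
It vanishes on $V$, because $T$ does. Extend $\ell$ through $\pi_\cE$, and change the defining function to $\bar F(x)=F(x)(1-\ell(x-y_0))$. Let $\bar\varphi,\bar M,\bar T,\bar Q$ be the corresponding objects. They satisfy \eqref{taylor}. On $\cE$, the form $\bar M$ agrees with $M$, and
\[
\bar T(u,v,v')=T(u,v,v')-\ell(u)\ip{Mv}{v'}-\ell(v)\ip{Mu}{v'}-\ell(v')\ip{Mu}v .
\]
Consequently $\bar T(u,v,v')=0$ whenever $v,v'\in V$. On the other hand $\bar T\ne0$, since $y_0$ is not reducible.

Put $\zeta(x)=1-\ell(x-y)/\rho$, so that $\bar\varphi=\zeta\varphi$. On the support of $W_y$ we have $\zeta=1+O(H^{-1})$, and a change of variable gives
\[
g_a(\varphi(x))=\int_{a/4\le|\alpha|\le4a}\hat g_a(\alpha\zeta(x))\,\zeta(x)\,e(\alpha\bar\varphi(x))\,d\alpha .
\]
The factor $\hat g_a(\alpha\zeta)\zeta$ can be absorbed in $W_y$. So \eqref{basic} holds with $\bar Q$ in place of $Q$. We use it with the cell $D_0$. Put $f(\alpha)=\cS(\alpha\bar Q;D_0,x)$ for $x\in\Omega$.

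Since $\bar T\neq0$, Lemma \ref{Lcub} with $m=1$ gives $f\lesssim H^{-1/4}$. Next subdivide $D_0$ into cells $D=D_{V,H}$. For $|x'-y|\lesssim H$, the polynomials $\rho^{-1}\bar T(x'-y,Dv,Dv)$ and $\rho^{-1}\bar T(Dv,Dv,Dv)$ have bounded coefficients. Hence $f(\alpha)\lesssim\Psi(\alpha\bar M;D)$. Lemmas \ref{Lsep} and \ref{Lint} now give $\Gamma(y)\lesssim H^{-(1-8/k)/4}$. This completes the proof of \eqref{G2}.

\medskip
{\bf 3.5. Proof of \eqref{med}.} Let $|\alpha|\asymp a$, where $\rho^{-1}\lesssim a\le\rho^{-1/4}$. Put $L=\min\{R,(\rho/a)^{1/3}\}$, and use rule (c) with $D=\rho I$ and $D'=LI$. We have $aL^3/\rho\le1$, so on each cell rule (b) replaces $\alpha\varphi$ by its quadratic Taylor polynomial. By \eqref{range},
\[
\frac1{aL^2}\lesssim\frac\rho{R^2}+\rho^{-1/3}\lesssim\rho^{-1/3}.
\]
Lemma \ref{Lquad}(b) with $V=\RR^d$, together with rule (a), gives
\[
\cS(\alpha\varphi;LI,x)\lesssim\min\{\rho^{-d/8},\omega(x)\}\lesssim\rho^{-4}\omega(x).
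\]
Integrating over $x$, we get $|\E\,w(Y/\rho)e(\alpha\varphi(Y))|\lesssim\rho^{-4}\le N^{-3/2}$. Since $\int|\hat g_a|\lesssim1$, this proves \eqref{med}.

\section{Separation of large maxima}

We shall split walks into parts that contain a fixed proportion of the frames. The bound \eqref{LO} and Lemma \ref{Lquad} hold for such parts as well, with other constants.

\medskip
{\bf 4.1.} We begin with quadratic phases.

\begin{lem}\label{Lquad}
Let $M$ be a symmetric matrix.

{\rm(a)} If $D$ is a cell and $\|MD\|\lesssim1$, then
\[
\Psi(M;D)\lesssim\prod_{i=1}^d\bigl(1+s_i(DMD)\bigr)^{-1/2}.
\]

{\rm(b)} Let $D=D_{V,L}$ with $\dim V=k$, and let $0<\beta\lesssim1$. If $\|M\|\lesssim\beta$ and $|\ip{Mv}v|\gtrsim\beta|v|^2$ on $V$, then
\[
\Psi(M;D)\lesssim\bigl(\beta+1/(\beta L^2)\bigr)^{k/2}.
\]
\end{lem}

\begin{proof}
(a) Put $M_0=DMD$ and let $\Pi$ be the product in the statement. Fix $z,W,\theta$. Split the frames into two halves and write $Y=Y_1+Y_2$. For $x\in\RR^d$ put
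\[
y_1=D^{-1}(Y_1-x),\qquad y_2=D^{-1}(Y_2-z+x),\qquad p_j(x)=\P\{|y_j|\le2\}.
\]
Insert $1=(\det D)^{-1}\int\chi_d(y_1)\,dx$ into the expectation that defines $\cS$. For fixed $x$, only $|y_1|\le1$ and $|y_2|\le2$ contribute. The phase is $\ip{M_0y_1}{y_2}$ plus a function of $y_1$ plus a function of $y_2$. Expand $W(y_1+y_2)$ by Fourier inversion, noting that $\|\hat W\|_1\lesssim1$. It then suffices to prove
\begin{equation}\label{bil}
\bigl|\E f_1(y_1)f_2(y_2)e(\ip{M_0y_1}{y_2})\bigr|\lesssim[D]\,\Pi\sqrt{p_1(x)p_2(x)}
\end{equation}
whenever $|f_j|\le\mathbf 1_{2\BB}$. Indeed, $\int\sqrt{p_1p_2}\,dx\lesssim\det D$ by the Cauchy--Schwarz inequality.

Let $U_1,U_2$ be uniform on $\BB$, independent of each other and of the walk. By \eqref{LO}, the vector $y_j^*=y_j+D^{-1}U_j$ has a density bounded by $O([D])$. We have
\[
\ip{M_0y_1}{y_2}=\ip{M_0y_1^*}{y_2^*}-\ip{DMU_1}{y_2^*}-\ip{y_1^*}{DMU_2}+\ip{MU_1}{U_2}.
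\]
The last three terms are a bilinear form, with bounded coefficients, in the bounded vectors $(U_1,y_1^*)$ and $(U_2,y_2^*)$. Expand its exponential in a power series. The left side of \eqref{bil} is then at most a constant times the supremum of
\[
\Bigl|\iint h_1(v_1)h_2(v_2)e(\ip{M_0v_1}{v_2})\,dv_1dv_2\Bigr|
\]
over functions $h_j$ supported in $3\BB$ with $\|h_j\|_\infty\lesssim[D]$ and $\|h_j\|_1\le p_j(x)$. These satisfy $\|h_j\|_2^2\lesssim[D]p_j(x)$.

By Plancherel's theorem, the kernel $e(sv_1v_2)$ defines an operator on $L^2[-3,3]$ of norm $O((1+|s|)^{-1/2})$. Diagonalizing $M_0$ and taking the tensor product of these operators, we obtain \eqref{bil}.

(b) Put $l=\min\{L,\max\{1,\beta^{-1}\}\}$ and $D'=D_{V,l}$. Then $\|MD'\|\lesssim1$ and $s_k(D'MD')\gtrsim\beta l^2$. By rule (c) and part (a),
\[
\Psi(M;D)\lesssim\Psi(M;D')\lesssim(\beta l^2)^{-k/2}.
\]
Finally, $1/(\beta l^2)\le\beta+1/(\beta L^2)$.
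\end{proof}

The next lemma shows that two large maxima can occur only if the difference of the two matrices is itself resonant.

\begin{lem}\label{Lsep}
Let $M,M'$ be symmetric. If $M-M'$ satisfies the hypothesis of part {\rm(a)} or {\rm(b)} of Lemma \ref{Lquad}, and $\Theta$ denotes the bound given there for $\Psi(M-M';D)$, then
\[
\Psi(M;D)\,\Psi(M';D)\lesssim\Theta+e^{-cN}.
\]
\end{lem}

\begin{proof}
Let $Y'$ be an independent copy of $Y$, with signs $\e'_{ij}$. Multiply one of the expectations defining $\Psi(M;D)$ by the conjugate of one defining $\Psi(M';D)$. The product is
\begin{equation}\label{prod}
\E\,W(D^{-1}(Y-z))\,\overline{W'(D^{-1}(Y'-z'))}\;e\bigl(\tfrac12\ip{MY}Y-\tfrac12\ip{M'Y'}{Y'}+l(Y,Y')\bigr),
\end{equation}
where $l$ is linear. Condition on the set $\mathcal I=\{(i,j):\e_{ij}=\e'_{ij}\}$. The vectors
\[
Z_+=\frac{Y+Y'}2=y_*+\sum_{\mathcal I}\e_{ij}x_{ij},\qquad Z_-=\frac{Y-Y'}2=\sum_{\mathcal I^c}\e_{ij}x_{ij}
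\]
are then independent. Except with probability $O(e^{-cN})$, each of $\mathcal I$ and $\mathcal I^c$ contains at least $2^{-d-1}n$ complete frames. Fix such a set $\mathcal I$, and fix the signs in the incomplete frames.

The integrand in \eqref{prod} vanishes unless $Z_-\in\frac12(z-z')+D\BB$. This event has probability $O([D])$. Given $Z_-$, the phase is a quadratic polynomial in $Z_+$ with Hessian $M-M'$. The product of the two weights is, up to a constant factor, an admissible weight for the cell $D$. By Lemma \ref{Lquad}, the expectation over $Z_+$ is $O([D]\Theta)$.

Thus \eqref{prod} is $O([D]^2\Theta+e^{-cN})$. Divide by $[D]^2\ge N^{-d}$.
\end{proof}

\begin{lem}\label{Lint}
Let $k>8$. Let $f$ be measurable on an interval of length $O(a)$, with $0\le f\lesssim\lambda_0$. Assume that $f(\alpha)f(\alpha')\lesssim(\beta+1/(\beta L^2))^{k/2}$ whenever $\beta=|\alpha-\alpha'|>0$. Then
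\[
\int f\lesssim L^{-2}\bigl(\lambda_0^{1-4/k}+a\lambda_0^{1-8/k}\bigr).
\]
\end{lem}

\begin{proof}
Two points of $\{f\ge\lambda\}$ are at distance either more than $c\lambda^{4/k}$ or at most $C\lambda^{-4/k}L^{-2}$. Cutting the interval into pieces of length $c\lambda^{4/k}$, we see that this set has measure $O((1+a\lambda^{-4/k})\lambda^{-4/k}L^{-2})$. Integrate over $0<\lambda\lesssim\lambda_0$.
\end{proof}

{\bf 4.2.} Now we turn to cubic phases.

\begin{lem}\label{Lcub}
Let $D$ be a cell with $\|D\|\lesssim H$. Let $Q$ be a real polynomial of degree at most three, whose third derivative $T$ satisfies $\|T\|\lesssim H^{-2}$. Assume that for some $K\ge0$ and some subspace $U$ of dimension $m\ge1$,
\[
1+s_{2m-1}\bigl(T(Du,D\,\cdot,D\,\cdot)\bigr)\gtrsim1+K|u|\qquad\text{for }u\in U,\ |u|\le2 .
\]
Then $\cS(Q;D,z)\lesssim(1+K)^{-(2m-1)/4}$ for every $z$.
\end{lem}

\begin{proof}
Absorb the linear phase in $Q$, and split the walk into halves, $Y=Y_1+Y_2$. Let $u,u'$ be independent and uniform on $U\cap\BB$. The function $p(h)=\P\{|h-Du|\le1\}/|\BB|$ is a probability density on $\RR^d$. So the expectation to be estimated equals $\int I(x)\,dx$, where
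\[
I(x)=\E\,p(Y_1-x)\,W(D^{-1}(Y-z))\,e(Q(Y)).
\]
Only $Y_2\in z-x+3D\BB$ contributes, and this event has probability $O([D])$. Let $Y_1'$ be an independent copy of $Y_1$. The Cauchy--Schwarz inequality in $Y_2$ gives
\[
|I(x)|^2\lesssim[D]\;\E\,p(Y_1-x)\,p(Y_1'-x)\,|I'|,
\]
where
\[
I'=\E_{Y_2}W(D^{-1}(Y_1+Y_2-z))\overline{W(D^{-1}(Y_1'+Y_2-z))}\,e\bigl(Q(Y_1+Y_2)-Q(Y_1'+Y_2)\bigr).
\]
The phase in $I'$ is quadratic in $Y_2$, with Hessian $M=T(Y_1-Y_1',\cdot,\cdot)$.

Suppose that $|Y_1-x-Du|\le1$ and $|Y_1'-x-Du'|\le1$. Then $\|MD\|\lesssim1$ and
\[
DMD=T(D(u-u'),D\,\cdot,D\,\cdot)+O(1).
\]
Lemma \ref{Lquad}(a) gives $|I'|\lesssim[D](1+K|u-u'|)^{-(2m-1)/2}$.

Given $u,u'$, the two conditions just imposed are independent. Since $\|D\|\lesssim H\le R$, each has probability $O(R^{-d}\omega_1(x))$ by \eqref{LO}, where $\omega_1$ is the weight $\omega$ of $Y_1$. Hence
\[
|I(x)|^2\lesssim[D]^2R^{-2d}\omega_1(x)^2\;\E(1+K|u-u'|)^{-(2m-1)/2}.
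\]
The last expectation is $O((1+K)^{-(2m-1)/2})$, because $(2m-1)/2<m$. Take square roots and integrate over $x$.
\end{proof}

\section{Expansions}

{\bf 5.1.} Here we prove \eqref{low1}. The argument is the standard one, cf.\ \cite{BR}.

Replace each $X_i$ by $\bar X_i=X_i\mathbf 1\{|X_i|\le R\}$. This changes the law of $S$ by at most $N\P\{|X|>R\}\le\e_N/N$ in total variation. Put $v(t)=\E\exp\{i\ip t{\bar X_1}/R\}$. The derivatives of $v$ of order $j$ are $O(N^{-j/2})$ for $j\le4$, and $O(\e_NN^{-2})$ for $j\ge5$.

For $|t|\le cR$ we have $|v-1|\le1/2$, and we put $\psi=N\log v$. By the chain rule and $\e_N\ge N^{-1/2}$, the derivatives of $\psi$ of order $3$ are $O(N^{-1/2})$, and those of any fixed order $j\ge5$ are $O(\e_N/N)$. For $j\le4$, the cumulants of order $j$ of $\bar X_1$ and $X$ differ by $O(\e_NN^{(j-4)/2})$. Taylor's formula therefore gives
\[
\eta(t):=\psi(t)+|t|^2/2=A_1(t)+A_2(t)+O\bigl(\e_NN^{-1}(1+|t|)^5\bigr),
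\]
and the remainder obeys the same bound after up to $d+1$ differentiations. In particular $\eta$ and these derivatives are $O(N^{-1/2}(1+|t|)^5)$. If $c$ is small, the bound on the third derivatives also gives $\operatorname{Re}\eta\le|t|^2/4+O(1)$.

Now use $v^N=e^{-|t|^2/2}e^\eta$ and
\[
e^\eta=1+\eta+\frac{\eta^2}2+\frac{\eta^3}2\int_0^1(1-s)^2e^{s\eta}\,ds .
\]
It follows that the difference between $v^N$ and the second function in \eqref{edge} is $O(\e_NN^{-1}e^{-|t|^2/8})$ for $|t|\le cR$, together with its derivatives up to order $d+1$.

Choose $\cK$ with $\hat\cK$ real, smooth, even, equal to one for $|\xi|\le c_1$ and zero for $|\xi|\ge2c_1$, where $4\pi c_1\le c$. Multiply the above difference by $\hat\cK(t/2\pi R)$, invert the Fourier transform, and integrate by parts $d+1$ times. The resulting density is $O(\e_NN^{-1}(1+|x|)^{-d-1})$.

Thus, if $\mu$ is the law of $S$, the total variation of $(\mu-G)*\cK$ is $O(\e_N/N)$. The same inversion shows that the total variation of $G-G*\cK$ is $O(N^{-2})$. These two bounds give \eqref{low1}.

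\medskip
{\bf 5.2.} Here we prove \eqref{low2}. We have
\[
\Xi_0(s)=\Xi_0(0)+s\int\!\!\int_0^1\vartheta_\pm(\alpha/A)\,\chi(\alpha/a_0)\,e(t\alpha s)\,dt\,d\alpha .
\]
Hence $f_0$ is a superposition, of total mass $O(\rho)$, of functions
\[
x\mapsto w_1(x/\rho)\,e(\alpha\varphi(x)),\qquad|\alpha|\le2c_2/\rho .
\]
Here $w_1$ is one of $w$, $wF$ and $(1-w)\mathbf 1_B$, and $\alpha=0$ in the last case. All three are smooth and compactly supported. The Fourier transform of such a function is
\[
\rho^d\int w_1(y)\,e\bigl(\rho(\alpha\rho F(y)-\ip\xi y)\bigr)\,dy .
\]
Choose $c_2$ so that $4c_2|\nabla F|\le c_1$ on the support of $w$. For $|\xi|\ge c_1$ the gradient of $\alpha\rho F(y)-\ip\xi y$ then has length at least $|\xi|/2$. Integration by parts gives
\[
|\hat f_0(\xi)|\lesssim\rho^{d+1}(\rho|\xi|)^{-q},\qquad|\xi|\ge c_1,
\]
for every fixed $q$. Since $1-\hat\cK$ vanishes for $|\xi|\le c_1$, the bound \eqref{low2} follows.

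\section{Appendix 1}

In this appendix $T$ is a symmetric trilinear form on a Euclidean space $\cE$ of dimension $n\ge5$. For a linear map $J$ we write $T\circ J=T(J\,\cdot,J\,\cdot,J\,\cdot)$. We use the basic properties of the dimension of semialgebraic sets, see \cite{BCR}.

\begin{lem}\label{LDL}
Let $1\le m\le n$. At least one of the following holds.

{\rm(1)} There is a subspace $U$ of dimension $m$ such that $T(u,\cdot,\cdot)$ has rank at least $2m-1$ for every non-zero $u\in U$.

{\rm(2)} There are subspaces $E_1,E_2$, of codimensions at most $m-1$ and $2m-2$, such that $T(E_1,E_2,E_2)=0$. In particular $T$ vanishes on $E_1\cap E_2$, which has codimension at most $3m-3$.
\end{lem}

\begin{proof}
Let $Z$ be the algebraic cone of those $u$ for which $T(u,\cdot,\cdot)$ has rank at most $2m-2$. Consider the pairs $(u,U)$ with $\dim U=m$, $u\in Z\cap U$ and $|u|=1$. They form a semialgebraic set of dimension $\dim Z-1+(m-1)(n-m)$. If (1) fails, this set maps onto the Grassmannian, whose dimension is $m(n-m)$. Hence $\dim Z\ge n-m+1$.

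So $Z$ contains a smooth submanifold of codimension at most $m-1$ on which the rank is constant. Fix a point $u_0$ of it. Let $E_1$ be the tangent space at $u_0$, and let $E_2$ be the kernel of $T(u_0,\cdot,\cdot)$.

Take $v,v'\in E_2$ and a smooth curve $u(s)$ in the submanifold with $u(0)=u_0$. As the rank is constant, there is a smooth curve $v(s)$ in the kernel of $T(u(s),\cdot,\cdot)$ with $v(0)=v$. Differentiate $T(u(s),v(s),v')=0$ at $s=0$. Since $T(u_0,\cdot,v')=0$, we get $T(\dot u(0),v,v')=0$.
\end{proof}

\begin{lem}\label{Lreg}
For every $H\ge1$ there is a symmetric map $0<\Lambda\le I$, with at most $13$ eigenvalues different from one, for which the following holds. Put $K_0=H\|T\circ\Lambda\|$. Then either $K_0\le C$, or there is a subspace $U$ of dimension $4$ such that
\[
s_7\bigl(H\,T(\Lambda u,\Lambda\,\cdot,\Lambda\,\cdot)\bigr)\ge cK_0|u|\qquad\text{for all }u\in U .
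\]
The constants $c,C>0$ depend only on $n$.
\end{lem}

\begin{proof}
Among all linear maps of norm at most one, let $\Lambda$ maximize
\begin{equation}\label{pot}
\frac{|\det\Lambda|^{5/23}}{1+H\|T\circ\Lambda\|}.
\end{equation}
The maximum exists and is positive. Multiplication on the right by an orthogonal map does not change \eqref{pot}, so we may take $\Lambda$ symmetric and positive definite.

Suppose that $s$ eigenvalues of $\Lambda$ are less than one. Multiply them by a number $t>1$ close to one. This multiplies \eqref{pot} by at least $t^{5s/23-3}$. Hence $5s/23\le3$, that is, $s\le13$.

Assume that $K_0>0$, and put $T_0=T\circ\Lambda/\|T\circ\Lambda\|$. Comparing $\Lambda$ with $\Lambda J$, we obtain
\begin{equation}\label{stable}
\|T_0\circ J\|\ge|\det J|^{5/23}-K_0^{-1}\qquad\text{whenever }\|J\|\le1 .
\end{equation}
Suppose that no constants $c,C$ work. Then there is a sequence of such forms $T_0$ with $K_0\to\infty$ and
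\[
\max_{\dim U=4}\ \min_{u\in U,\,|u|=1}s_7(T_0(u,\cdot,\cdot))\to0 .
\]
Let $T_\infty$ be a limit point. By continuity, $T_\infty$ fails alternative (1) of Lemma \ref{LDL} with $m=4$. So there are subspaces $E_1,E_2$, of codimensions at most $3$ and $6$, with $T_\infty(E_1,E_2,E_2)=0$. By symmetry,
\begin{equation}\label{van}
T_\infty(E_1+E_2,\ E_1\cap E_2,\ E_1\cap E_2)=0 .
\end{equation}

For $0<t<1$ define $J$ as follows. It is the identity on $E_1\cap E_2$. It is multiplication by $\sqrt t$ on the orthogonal complement of $E_1\cap E_2$ in $E_1+E_2$, and multiplication by $t$ on $(E_1+E_2)^\perp$. Then
\[
\det J=t^{(\operatorname{codim}E_1+\operatorname{codim}E_2)/2}\ge t^{9/2},
\]
while \eqref{van} gives $\|T_\infty\circ J\|=O(t)$. Passing to the limit in \eqref{stable}, we find $t^{45/46}=O(t)$. This is false as $t\to0$.
\end{proof}

\section{Appendix 2}

\begin{lem}\label{Lwalk}
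There is a constant $C_0$, depending only on $d$ and $M_*$, such that the law of $S$ is a mixture of laws of walks, apart from a part of mass $O(e^{-cN})$. Every walk satisfies \eqref{LO}.
\end{lem}

\begin{proof}
Let $X_i'$ be independent copies of the $X_i$, and let $\e_i$ be independent symmetric signs. Put $x_i=(X_i-X_i')/2$. Then $S$ has the same law as
\[
\sum_{i=1}^N\frac{X_i+X_i'}2+\sum_{i=1}^N\e_ix_i .
\]
The determinant of $x_1,\dots,x_d$ has second moment $d!\,2^{-d}$. By Hadamard's inequality its fourth moment is at most $M_*^d$. By the Paley--Zygmund and Markov inequalities, with probability at least $p=p(d,M_*)>0$ this determinant is bounded away from zero and all $d$ vectors are bounded. They then form a frame, if $C_0$ is large enough.

Divide the indices into $\lfloor N/d\rfloor$ groups of size $d$ and a remainder. By Hoeffding's inequality, at least $pN/4d$ groups are frames, except with probability $O(e^{-cN})$. Condition on all $X_i,X_i'$ and on the signs outside these groups. Taking $C_0\ge4d/p$ proves the first assertion.

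For a walk $Y$ and $|\xi|\le1/(4C_0)$,
\[
|\E\,e(\ip\xi Y)|=\prod_{i,j}|\cos2\pi\ip\xi{x_{ij}}|\le e^{-cN|\xi|^2}.
\]
Majorize the indicator of $x+\BB$ by a non-negative Schwartz function whose Fourier transform is supported in this range of $\xi$. This gives $\P\{|Y-x|\le1\}\lesssim R^{-d}$.

To insert the factor $\omega(x)$, write $Y-y_*$ as the sum of two independent centered halves. If $|Y-x|\le1$, one of the halves has length at least $(|x-y_*|-1)/2$. By Hoeffding's inequality this has probability $O(\omega(x))$. Apply the bound just proved to the other half.
\end{proof}

\end{document}
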